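\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}

\newcommand{\re}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\paragraph{\textmd{\textit{#1}}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The fastest decay of a passive scalar\\ stirred by a regular flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffusive scalar advected on the torus by a bounded incompressible flow cannot decay faster than a double exponential. The Batchelor scale conjecture predicts that, for regular flows, it cannot decay faster than an exponential.

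We show that the true threshold is $\exp(-\exp(c\sqrt t))$, in every dimension $d\geq2$. No velocity field that is bounded in a H\"older space produces a faster rate. For every $k$, this rate is attained by fields that are arbitrarily small in $C^k$. For fields that are bounded in all the spaces $C^k$, the threshold is $\exp(-\exp(o(\sqrt t)))$. In particular, the conjecture fails for smooth flows in dimension two.

The examples are infinite chains of bridges between Fourier modes, each obtained by truncating a heteroclinic connection.

\vspace{3ex}
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35K10, 35B40, 35B60, 76F25.
\end{abstract}

\section{Introduction}

Let $\T^d=\re^d/2\pi\Z^d$, let $\kappa>0$, and let $u:[0,+\infty)\times\T^d\to\re^d$ be a bounded measurable divergence-free vector field. We study the advection-diffusion equation
\begin{equation}\label{AD}
\theta_t+u\cdot\nabla\theta=\kappa\Delta\theta,
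\qquad \theta(0)=\theta_0,
\end{equation}
where $\theta_0\in L^2(\T^d)$ is nonzero and has zero mean. The energy identity
\begin{equation}\label{energy}
\frac{d}{dt}\|\theta(t)\|_{L^2}^2=-2\kappa\|\nabla\theta(t)\|_{L^2}^2
\end{equation}
shows that $\theta$ decays at least exponentially, and that stirring accelerates the decay by creating small scales. The question is how fast the decay can be when a norm of $u(t)$ is bounded uniformly in time.

\head{Lower bounds and counterexamples}

The following is known.
\begin{enumerate}
\item (General lower bound). Every solution satisfies
\begin{equation}\label{double}
\|\theta(t)\|_{L^2}\geq\|\theta_0\|_{L^2}\exp(-Ce^{Ct})
\end{equation}
for some constant $C$. This goes back to Poon~\cite{Poon}. Miles and Doering~\cite{MD} proved bounds of this form in terms of the supremum of $|u|$ or of $|\nabla u|$.

\item (The Batchelor scale). According to the heuristics of Batchelor~\cite{Batchelor}, the length scale $\|\theta\|_{H^{-1}}/\|\theta\|_{L^2}$ stops decreasing when diffusion balances stretching. The two-dimensional computations in~\cite{MD} display this saturation for locally-in-time optimal stirring. They led to the conjecture that, for regular fields, (\ref{double}) can be replaced by an exponential lower bound.

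\item (Random fields). An exponential lower bound holds almost surely for scalars advected by the two-dimensional stochastic Navier--Stokes equations with suitable noise, see~\cite{HPRY}.

\item (Superexponential examples). Rowan~\cite{Rowan} constructed solutions that decay at a double exponential rate with $u$ merely bounded on $\T^2$, at rate $e^{-ct^2}$ with $u$ uniformly Lipschitz on $\T^3$, and at some superexponential rate with $u$ uniformly smooth in space on $\T^4$. A complex-valued double exponential example with bounded drift is due to Krymskii, Logunov and Pagano~\cite{KLP}.
\end{enumerate}

To the best of our knowledge, two questions remained open. The first is whether the conjecture holds for Lipschitz fields when $d=2$, or for smooth fields when $d\in\{2,3\}$. The second is the optimal rate for regular fields in any dimension, where no improvement of (\ref{double}) was known and the examples were very far from it.

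\head{Simple modes}

When $u=0$, the functions $e^{in\cdot x-\kappa|n|^2t}$ with $n\in\Z^d$ solve the equation. We call them \emph{simple modes}. Up to normalization, the sum of two simple modes with different decay rates approaches one of them as $t\to-\infty$ and the other as $t\to+\infty$. It is therefore a \emph{heteroclinic connection} in the projective space. Such a connection always goes from the higher frequency to the lower one, whereas fast decay requires the opposite.

\head{Our result}

We answer both questions. Theorem~\ref{thm:lower} shows that, if $u$ is bounded in $C^\alpha$ for some $\alpha>0$ and $|u|\leq M$, then for large times
\[
\|\theta(t)\|_{L^2}\geq\exp\left(-\exp\left(CM\sqrt{t/(\alpha\kappa)}\right)\right).
\]
Theorem~\ref{thm:main} provides, for every $M>0$ and every integer $k\geq1$, a field on $\T^2$ that is bounded in $C^k$ and satisfies $|u|\leq M$, and a solution such that for large times
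\[
\|\theta(t)\|_{L^2}\leq\exp\left(-\exp\left(cM\sqrt{t/(k\kappa)}\right)\right).
\]
The constants $c$ and $C$ are absolute. Thus the dependence on time, amplitude, diffusivity and regularity is sharp. We also determine the threshold for uniformly smooth fields.

\head{Overview of the technique}

The plan of the construction comes from the work of Ghisi and Gobbino~\cite{GG} on Kirchhoff equations. They truncate a heteroclinic connection where it is exponentially close to its limits, and obtain a \emph{bridge} that joins two simple modes exactly, in finite time, at an exponentially small cost. Then they concatenate bridges at higher and higher frequencies. In our problem there is no external force, so the cost has to be paid by a real divergence-free field. We proceed in three steps.
\begin{itemize}
\item We truncate the connections of the heat equation (Proposition~\ref{prop:turn}). This rotates the wave vector at a negligible cost, and shortens it slightly.

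\item We truncate a connection between two eigenfunctions of a steady shear flow (Proposition~\ref{prop:up}). This connection also lowers the frequency. However, now the two waves exchange dominance at different times in different places. This leaves room to twist the phase where only one wave matters, and the twisted bridge \emph{raises} the frequency.

\item We alternate the two kinds of bridges (Proposition~\ref{prop:cycle}). At frequency $m$ the truncation errors have to be a negative power of $m$, and this makes $\log m$ grow with speed of order $1/\log m$.
\end{itemize}

Passing from one Fourier mode to another by means of shear flows is also the scheme of~\cite{Rowan}. Truncating a wave where another one dominates is a classical device in counterexamples to unique continuation, see~\cite{Plis,Meshkov,KLP}.

The lower bound follows from a Carleman estimate. Near a frequency $\xi$ the equation becomes a Cauchy--Riemann equation in the plane spanned by time and by $\xi$, and the drift becomes a bounded potential. We smooth this potential by multiplying by an exponential factor. Factors of this kind are familiar from the similarity principle, from inverse problems~\cite{Sun}, and from the planar Landis problem~\cite{KSW}.

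\head{Consequences}

No uniform bound on the space derivatives of the velocity enforces a smallest length scale, not even in the plane (Corollary~\ref{cor:batchelor}). A positive result on the Batchelor scale therefore needs some further hypothesis, such as randomness or genericity. On the other hand, double exponential decay is a phenomenon of rough fields only.

\head{Structure of the paper}

Section~\ref{sec:statements} contains the statements. The examples are constructed in Section~\ref{sec:examples}, and the lower bound is proved in Section~\ref{sec:lower}.

\section{Statements}\label{sec:statements}

All the norms $C^\alpha$ refer to the space variables, unless otherwise specified. The exponent $\alpha$ may be larger than one.

\begin{defn}[Decay exponent and lowest frequency]
For a solution of (\ref{AD}) and $t>0$ we set
\[
D_\theta(t):=\log\log\frac{\|\theta_0\|_{L^2}}{\|\theta(t)\|_{L^2}},
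\qquad
N_\theta(t):=\min\left\{|n|:\widehat\theta(t,n)\neq0\right\}.
\]
\end{defn}

Exponential decay corresponds to $D_\theta(t)\sim\log t$, while (\ref{double}) gives a linear upper bound for $D_\theta(t)$.

\begin{thm}[Speed limit for regular fields]\label{thm:lower}
There exists an absolute constant $C_*$ with the following property. Let $d\geq2$, $\kappa>0$, $\alpha>0$, and let $u$ be a divergence-free field with $\sup_t\|u(t)\|_{C^\alpha}<+\infty$ and $|u|\leq M$. Then every nonzero mean-zero solution of (\ref{AD}) satisfies
\[
\limsup_{t\to+\infty}\frac{D_\theta(t)}{\sqrt t}\leq\frac{C_*M}{\sqrt{\alpha\kappa}}.
\]
In particular, if $\sup_t\|u(t)\|_{C^j}<+\infty$ for every $j$, then $D_\theta(t)=o(\sqrt t)$.
\end{thm}

\begin{thm}[The speed limit is attained]\label{thm:main}
There exist absolute positive constants $c_*,\Gamma_1,\Gamma_2,\ldots$ with the following property. Let $d\geq2$, $\kappa>0$, $M>0$, and let $k\geq1$ be an integer. For each of the two statements below there exist a positive integer $m$ and a divergence-free field $u\in C^\infty([0,+\infty)\times\T^d)$, with
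\begin{equation}\label{u-bounds}
|u|\leq M,\qquad \sup_{t\geq0}\|u(t)\|_{C^j}\leq\Gamma_jM\quad\text{for }1\leq j\leq k,
\end{equation}
such that the statement holds for the solution with $\theta_0=\cos(mx_1)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Finite regularity).} One has
\[
\liminf_{t\to+\infty}\frac{\min\{D_\theta(t),\log N_\theta(t)\}}{\sqrt t}\geq\frac{c_*M}{\sqrt{k\kappa}}.
\]
\item \emph{(Infinite regularity).} Let $g$ be a nondecreasing function, prescribed in advance, with $g(t)=o(\sqrt t)$. Then $\sup_t\|u(t)\|_{C^j}<+\infty$ for every $j$, and
\[
\min\{D_\theta(t),\log N_\theta(t)\}\geq g(t)\qquad\text{for all large }t.
\]
\end{enumerate}
\end{thm}

When the diffusivity is small, the initial datum can be any Fourier mode.

\begin{cor}[No Batchelor scale in the plane]\label{cor:batchelor}
Let $n\in\Z^2\setminus\{0\}$ and $k\geq1$. For every sufficiently small $\kappa>0$ there exists a smooth divergence-free field on $[0,+\infty)\times\T^2$, bounded in every $C^j$ and with $\sup_t\|u(t)\|_{C^k}\leq1$, such that the solution with $\theta_0=\cos(n\cdot x)$ satisfies
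\[
\lim_{t\to+\infty}\frac{\|\theta(t)\|_{H^{-1}}}{\|\theta(t)\|_{L^2}}=0,
\qquad
\lim_{t\to+\infty}\frac1t\log\|\theta(t)\|_{L^2}=-\infty.
\]
\end{cor}

\begin{rmk}[Time regularity]
Theorem~\ref{thm:lower} needs only measurability in time. The fields in Theorem~\ref{thm:main} are smooth in time, but their time derivatives are not bounded as $t\to+\infty$. We do not determine the optimal rate under uniform bounds on the time derivatives.
\end{rmk}

\begin{rmk}[Structure of the examples]
At each time our field is a shear flow. As in the optimal stirring problem, it is designed for a given datum and a given diffusivity. We make no claim of fast decay for generic data.
\end{rmk}

\begin{rmk}[Continuous fields]\label{rmk:cont}
If $u$ is bounded, and the functions $u(t)$ merely have a common modulus of continuity, our proof gives $D_\theta(t)=o(t)$. Hence double exponential decay is already impossible in this class.
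\end{rmk}

\section{Construction of the examples}\label{sec:examples}

The substitution $\theta(t)\mapsto\theta(t/\kappa)$, $u(t)\mapsto\kappa^{-1}u(t/\kappa)$ reduces both theorems to the case $\kappa=1$, which we assume from now on. In this section we also take $d=2$, since the examples extend trivially to higher dimension. We work with complex solutions, and take the real part at the end.

\begin{defn}[Bridges]
A \emph{bridge} of length $T$ from $n\in\Z^2$ to $n'\in\Z^2$ is a smooth real divergence-free field on $[0,T]\times\T^2$, vanishing near $t=0$ and $t=T$, for which the solution with datum $e^{in\cdot x}$ is a nonzero multiple of $e^{in'\cdot x}$ at time $T$. The bridge \emph{stays above} $R$ if this solution never has Fourier modes of length less than $R$.
\end{defn}

By linearity, bridges can be concatenated.

\subsubsection*{Shear flows and truncation errors}

Let $(y,z)$ be orthonormal linear coordinates in the plane, let $p\neq0$, and let $W(t,y)$ be real. The field $u=p^{-1}W(t,y)\,e_z$ is divergence-free, and $e^{ipz-p^2t}f(t,y)$ solves (\ref{AD}) if and only if
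\begin{equation}\label{1D}
f_t-f_{yy}+iWf=0.
\end{equation}
When the field and the solution are well defined on $\T^2$, all Fourier modes of the solution have length at least $|p|$.

We show how to turn an approximate solution of (\ref{1D}) into an exact one, while keeping the potential real. Below, ``periodic'' refers to the variable $y$ and to a fixed period, and $\av{\cdot}$ is the mean over a period.

Let $W_0$ be real, smooth and periodic. Let $F(t,y)$ be a smooth function such that $e^{-i\nu y}F$ is periodic for some $\nu\in\re$. Let $\Omega$ be a periodic open set where $F\neq0$, and define on $\Omega$
\[
E:=\frac{F_t-F_{yy}+iW_0F}{F},\qquad X+iY:=\frac{F_y}{F},
\]
with $X$ and $Y$ real. We assume that $Y\neq0$ in $\Omega$, and that the support of $F_t-F_{yy}+iW_0F$ is contained in $\Omega$.

\begin{lemma}[Correction of an approximate solution]\label{lemma:correct}
Let $r(t,y)$ be real, smooth and periodic, with support contained in $\Omega$. Set
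\begin{equation}\label{GB}
G:=\Re E+r_t-r_{yy}-r_y^2-2Xr_y,
\qquad
B:=-\frac{G}{Y\left(1+\sqrt{1-G/Y^2}\right)}
\end{equation}
in $\Omega$, and extend $E$, $G$, $B$ by zero. Assume that $G<Y^2$ in $\Omega$, and that $\av{B}$ does not depend on $t$. Let $b(t,y):=\int_0^yB(t,y')\,dy'$.

Then $f:=Fe^{r+ib}$ solves (\ref{1D}) with the real smooth periodic potential
\begin{equation}\label{W}
W:=W_0-\Im E-b_t+B_y+2r_yB+2XB+2Yr_y,
\end{equation}
and $e^{-i(\nu+\av B)y}f$ is periodic.
\end{lemma}

\begin{proof}
Outside the supports of $E$ and $r$, the function $b$ is locally independent of $y$ and $W=W_0-b_t$, so the equation holds there. In $\Omega$ we set $\gamma=r+ib$ and compute
\[
\frac{f_t-f_{yy}+iWf}{f}=E+i(W-W_0)+\gamma_t-\gamma_{yy}-\gamma_y^2-2(X+iY)\gamma_y.
\]
The real part is $B^2+2YB+G$, which vanishes by (\ref{GB}). The imaginary part vanishes by (\ref{W}). Finally, $b-\av By$ is periodic, and hence so is $b_t$.
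\end{proof}

We record a special case. Suppose that $\Omega$ is a union of time strips, and that $|Y|\geq Y_0>0$ and $|E|\leq Y_0^2/4$ there. If $r=r(t)$, then $G=\Re E+r'(t)$. At each time $Y$ has constant sign, and $B$ is a strictly monotone function of $G$ that vanishes for $G=0$. Hence there is a unique value $r'(t)$ such that
\begin{equation}\label{scalar}
\av B=0,\qquad |r'(t)|\leq\max_y|E(t,y)|.
\end{equation}
It is smooth in $t$ by the implicit function theorem. If the times outside $\Omega$ form an interval, we choose the primitive $r$ that vanishes on it, and Lemma~\ref{lemma:correct} applies. In every time interval where $E=0$ we have $W=W_0$, and $f$ is a constant multiple of $F$.

\head{Notation}
We fix a smooth odd nondecreasing function $\sigma$, with $\sigma(\tau)=0$ for $|\tau|\leq1/2$ and $\sigma(\tau)=1$ for $\tau\geq1$. Its positive and negative parts $\sigma_+$ and $\sigma_-$ are smooth. Given two solutions $F_1$, $F_2$ and a function $\tau(t,y)$, the \emph{truncated connection} is
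\begin{equation}\label{trunc}
F:=(1-\sigma_+(\tau))F_1+(1-\sigma_-(\tau))F_2.
\end{equation}
It equals $F_1$ for $\tau\leq-1$, it equals $F_1+F_2$ for $|\tau|\leq1/2$, and it equals $F_2$ for $\tau\geq1$.

Given $k$, we set $A:=2k+20$. Constants in the notation $O(\cdot)$ may depend on $k$.

\subsubsection*{A bridge that rotates the wave vector}

\begin{prop}[Rotation]\label{prop:turn}
Let $k\geq1$, let $m$ be large enough depending on $k$, and let $\ell\geq A\log m$. Let $n,n'\in\Z^2$ have lengths in $[0.99m,1.01m]$, and assume that
\[
|n\cdot n'|\leq m^2/100,\qquad |n|^2-|n'|^2\geq m.
\]
Then there exists a bridge from $n$ to $n'$, of length at most $4\ell/m$, that stays above $m/2$ and satisfies $\|u(t)\|_{C^k}\leq1/m$.
\end{prop}

\begin{proof}
We take the $y$-axis in the direction of $n-n'$. In the coordinates $(y,z)$ we have $n=(\nu_1,p)$ and $n'=(\nu_2,p)$, where $\nu_1$, $-\nu_2$ and $|p|$ lie in $[m/2,2m]$. We use the period $2\pi/|n-n'|$, so that periodic functions of $y$ are well defined on $\T^2$. Let
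\[
W_0=0,\qquad F_j=e^{i\nu_jy-\nu_j^2t},\qquad \tau=\frac{(|n|^2-|n'|^2)\,t}{\ell}\in[-2,2].
\]
Let $F$ be given by (\ref{trunc}), and let $\Omega=\{|\tau|>1/4\}$. Since $|F_2/F_1|=e^{\ell\tau}$, in $\Omega$ we have $F\neq0$ and $|Y|\geq m/4$.

The error $E$ is supported in $1/2\leq|\tau|\leq1$. There the ratio between the smaller and the larger wave has modulus at most $e^{-\ell/2}\leq m^{-k-10}$. Each derivative in $y$ costs a factor $O(m)$, and each derivative in $t$ costs a factor $O(m^2)$. Hence
\[
\partial_t^a\partial_y^jE=O\left(m^{2+2a+j}e^{-\ell/2}\right),
\qquad
\partial_t^a\partial_y^j(X+iY)=O\left(m^{1+2a+j}\right)
\]
for $a\leq1$ and $j\leq k+1$.

We define $r(t)$ by (\ref{scalar}). Then $r'=O(m^2e^{-\ell/2})$, and differentiating $\av B=0$ gives $r''=O(m^4e^{-\ell/2})$. Therefore $\partial_t^a\partial_y^jB=O(m^{1+2a+j}e^{-\ell/2})$, and (\ref{W}) yields
\[
\|W(t)\|_{C^k}=O(m^{k+3}e^{-\ell/2})=O(m^{-7}).
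\]
For $|\tau|\geq1$ we have $W=0$, and $f$ is a nonzero multiple of $F_1$ or of $F_2$. After a translation in time, $u=p^{-1}We_z$ is the required bridge.
\end{proof}

\subsubsection*{A heteroclinic connection for a steady shear flow}

In this subsection and the next one the period is $2\pi$. We consider positive integers $\xi$ and $L$ such that
\begin{equation}\label{adm}
A\log\xi\leq\ell\leq3A\log\xi,\qquad\text{where }\ell:=2L+\frac12,
\end{equation}
and we set
\[
W_0(y):=2\xi\ell\cos y,\qquad \xi_1:=\xi+\frac\ell2,\qquad \xi_2:=-\xi+\frac\ell2.
\]
Both $\xi_1$ and $\xi_2$ belong to $\Z+1/4$. This avoids a resonance between opposite wave numbers.

\begin{lemma}[Two eigenfunctions]\label{lemma:eigen}
If $\xi$ is large enough depending on $k$, then equation (\ref{1D}) with $W=W_0$ has two solutions
\[
F_j(t,y)=\exp\left(i\xi_jy+P_j(y)-\lambda_jt\right),\qquad j=1,2,
\]
where $P_j$ is smooth, periodic and has zero mean, $\lambda_j=\xi_j^2+O(\ell^2)$, and
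\[
\|P_1-\ell\sin y\|_{C^{k+3}}+\|P_2+\ell\sin y\|_{C^{k+3}}=O(\ell^2/\xi).
\]
\end{lemma}

\begin{proof}
Let $\nu\in\mathbb C$ with $|\nu-\xi_j|\leq1/100$. The function $\exp(i\nu y+\int Q\,dy-\lambda t)$ is a solution if and only if
\begin{equation}\label{riccati}
Q'+2i\nu Q+Q^2-iW_0=\nu^2-\lambda.
\end{equation}
We define trigonometric polynomials with zero mean by
\[
Q_0:=\frac{W_0}{2\nu},\qquad Q_{a+1}:=Q_0-\frac{Q_a'+Q_a^2-\av{Q_a^2}}{2i\nu}.
\]
By induction, for each fixed $a$ we have $Q_{a+1}-Q_a=O(\ell^{a+2}\xi^{-a-1})$, together with any fixed number of derivatives.

We set $\lambda:=\nu^2-\av{Q_a^2}$ and $Q:=Q_a+q$. Then (\ref{riccati}) becomes
\begin{equation}\label{q}
q'+2(i\nu+Q_a)q=2i\nu(Q_{a+1}-Q_a)-q^2.
\end{equation}
Over one period, solutions of the homogeneous linear equation are multiplied by $e^{-4\pi i\nu}$, which is close to $-1$. By variation of constants, the operator on the left has an inverse on continuous periodic functions, with norm at most $Ce^{C\ell}\leq C\xi^{3CA}$. Here $C$ is absolute once $\xi$ is large.

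We fix $a$ large, depending on $k$. The contraction principle then gives a periodic solution $q_\nu$ of (\ref{q}), continuous in $\nu$, with $\|q_\nu\|_{C^0}=O(\xi^{-k-4})$. It is smooth, and repeated use of (\ref{q}) gives $\|q_\nu\|_{C^{k+2}}=O(\xi^{-2})$.

By Brouwer's theorem there exists $\nu$ in our disc with $\nu=\xi_j+i\av{q_\nu}$, that is, $i\nu+\av Q=i\xi_j$. We let $P_j$ be the primitive of $Q-\av Q$ with zero mean. The estimates follow because $Q_0=\pm\ell\cos y+O(\ell^2/\xi)$.
\end{proof}

The connection that we need is $F_1+F_2$. We introduce the variables
\[
s:=2\xi t\in[-6,6],\qquad \tau:=s-2\sin y.
\]
Since $\xi_1^2-\xi_2^2=2\xi\ell$, we have
\begin{equation}\label{ratio}
F_2/F_1=\exp\left(-2i\xi y+\ell\tau+O(\ell^2/\xi)\right),
\end{equation}
where the remainder is measured in $C^{k+3}$ with respect to $(s,y)$. The two waves exchange dominance along the curve $s=2\sin y$. What matters is that $s$ is not constant on this curve.

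\subsubsection*{A bridge that raises the frequency}

\begin{prop}[Transition to a higher simple mode]\label{prop:up}
There exist absolute constants $K_0,K_1,\ldots$ with the following property. Let $k\geq1$, and let $\xi$ and $L$ satisfy (\ref{adm}), with $\xi$ large enough depending on $k$.

Then for every integer $p>0$ there exists a bridge from $(\xi-L,p)$ to $(-\xi-L,p)$, of length $6/\xi$, that stays above $p$ and satisfies
\[
\|u(t)\|_{C^j}\leq K_j\,\frac{\xi\ell}{p}\qquad\text{for }0\leq j\leq k.
\]
\end{prop}

\begin{proof}
We take $(y,z)=(x_1,x_2)$. Let $F$ be the truncated connection (\ref{trunc}), with $F_1$, $F_2$ and $\tau$ as above, and let $\Omega=\{|\tau|>1/4\}$. By (\ref{ratio}), $F$ and $Y$ do not vanish in $\Omega$. We want to apply Lemma~\ref{lemma:correct} with
\begin{equation}\label{twist}
\av B=-c,\qquad\text{where }c:=2L+\frac14,
\end{equation}
because $\xi_1-c=\xi-L$ and $\xi_2-c=-\xi-L$.

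In this proof, estimates on functions are in the norm $C^{k+1}$ with respect to $(s,y)$. In the region $|\tau|\geq1/2$, the ratio between the smaller and the larger wave, and its derivatives up to order $k+3$, are $O(\xi^{k+3}e^{-\ell/2})=O(\xi^{-7})$. Hence in this region
\begin{equation}\label{EXY}
E=O(1),\qquad X=O(\ell),\qquad Y=-\xi\sgn\tau+O(\ell).
\end{equation}

\head{Definition of the amplitude}
We fix a smooth function $\eta(s)$, equal to $1$ for $|s|\leq4$ and to $0$ for $|s|\geq5$. Given a real function $h\in C^{k+1}([-6,6])$, we set
\begin{gather*}
\rho(s,y):=\int_{2\sin y}^sh(s')\,\sigma(s'-2\sin y)\,ds',
\\
r:=\eta\rho+(1-\eta)\left(\av\rho-\Re P_j\right),
\end{gather*}
where $j=1$ for $s<0$ and $j=2$ for $s>0$. Then $r=0$ for $|\tau|\leq1/2$. Derivatives of $\rho$ in $y$ fall only on $\sigma$, so they require no regularity of $h$. For $|s|\geq4$ we have $\sigma(\tau)=\sgn\tau=\sgn s$. It follows that
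\begin{equation}\label{rs}
r_s=h(s)\sigma(\tau)+\eta'(s)\left(\rho-\av\rho+\Re P_j\right),
\end{equation}
and, since the last bracket has zero mean,
\[
\av{r_s\sgn\tau}=\omega(s)h(s),\qquad\text{where }\omega(s):=\av{|\sigma(s-2\sin y)|}.
\]
The function $\omega$ is smooth. It is also \emph{strictly positive}, because for every $s$ there are values of $y$ with $|s-2\sin y|>1$.

\head{Choice of $h$}
Let $h$ vary in the ball $\|h+c/\omega\|_{C^{k+1}}\leq1$. Then $r$, $r_s$, $r_y$ and $r_{yy}$ are $O(\ell)$, and they are affine functions of $h$ with Lipschitz constant $O(1)$. From (\ref{GB}) and (\ref{EXY}) we obtain $G=2\xi r_s+O(\ell^2)$ and $G/Y^2=O(\ell/\xi)$. Therefore
\begin{equation}\label{B-exp}
B=r_s\sgn\tau+R[h],\qquad R[h]=O(\ell^2/\xi).
\end{equation}
Since $\partial B/\partial G=-(2Y)^{-1}(1-G/Y^2)^{-1/2}$, the map $h\mapsto R[h]$ has Lipschitz constant $O(\ell/\xi)$. Condition (\ref{twist}) now reads
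\[
h=-\frac{c+\av{R[h]}}{\omega},
\]
and for large $\xi$ it has a solution in the ball by the contraction principle.

This solution is smooth. Indeed, if $h$ is of class $C^a$, then $\rho$ and its derivatives in $y$ are of class $C^{a+1}$. Regarding them as given, and using (\ref{rs}), we can view (\ref{twist}) as an equation of class $C^{a+1}$ in the two variables $s$ and $h(s)$. Its derivative in the second variable is $\omega(s)+O(\ell/\xi)\neq0$, so $h$ is of class $C^{a+1}$.

Lemma~\ref{lemma:correct} now provides a smooth $2\pi$-periodic solution $f$ and a real potential $W$. We subtract $\av W$ from $W$, which amounts to multiplying $f$ by a unimodular function of $t$.

\head{Behavior at the endpoints}
For $|s|\geq5$ we have $F=F_j$, and $|f|=\exp(\av\rho-t\Re\lambda_j)$ does not depend on $y$. If we write $f=|f|e^{iS}$, then (\ref{1D}) gives $S_y^2=-\partial_t\log|f|$. Hence $S_y$ does not depend on $y$, and it coincides with its mean $\xi_j-c$. Equation (\ref{1D}) then shows that $W$ does not depend on $y$, so that $W=0$.

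Thus $f$ is a nonzero multiple of $e^{i(\xi-L)y}$ for $s\leq-5$, and of $e^{-i(\xi+L)y}$ for $s\geq5$. The field $u=p^{-1}We_z$ is a bridge of length $12/(2\xi)$.

\head{Size of the velocity}
As $\xi\to+\infty$ with $k$ fixed, $h/\ell\to-1/\omega$ in $C^{k+1}$, and $P_j/\ell\to\pm\sin y$ in $C^{k+3}$. By the definition of $r$ and by (\ref{B-exp}), the functions $r_y/\ell$ and $B/\ell$ converge in $C^{k+1}$ to smooth functions that depend only on $\sigma$ and $\eta$. Before the subtraction of the mean, formula (\ref{W}) gives
\[
W=2\xi\left(\ell\cos y-b_s-r_y\sgn\tau\right)+O(\ell^2)\qquad\text{in }C^k.
\]
Hence $W/(\xi\ell)$ converges in $C^k$ to a smooth function that does not depend on $k$. This proves the bounds, with absolute constants $K_j$.
\end{proof}

\subsubsection*{A cycle of bridges}

\begin{prop}[One cycle]\label{prop:cycle}
For every $k\geq1$ and $\delta>0$ there exists $m_*(k,\delta)$ with the following property. For every integer $m\geq m_*(k,\delta)$ there exist an integer $m^+\in(m,2m]$ and a bridge from $(m,0)$ to $(m^+,0)$ that stays above $m/2$ and satisfies
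\[
\|u(t)\|_{C^j}\leq5K_j\delta\qquad\text{for }0\leq j\leq k.
\]
Moreover, its length $T$ satisfies
\begin{equation}\label{gain}
\frac{1}{A\log m}\leq T\leq1,
\qquad
(\log m^+)^2-(\log m)^2\geq\frac{\delta^2T}{60A}.
\end{equation}
\end{prop}

\begin{proof}
We set
\[
L:=\left\lceil\frac A2\log m\right\rceil,\quad
\ell:=2L+\frac12,\quad
a:=\left\lceil\frac{\delta m}{\ell}\right\rceil,\quad
p:=\left\lfloor\sqrt{m^2-2a^2}\right\rfloor.
\]
For large $m$ we have $A\log m\leq\ell\leq2A\log m$. Moreover $a/m\to0$ and $a^2/m\to+\infty$ as $m\to+\infty$. The cycle has three parts.

First we go from $(m,0)$ to $(a,p)$ by Proposition~\ref{prop:turn}, which applies because $m^2-a^2-p^2\geq a^2\geq m$.

Then we apply Proposition~\ref{prop:up} repeatedly, reflecting $x_1$ whenever the first component is negative. Each step increases the modulus of this component by $2L$. We stop when the modulus reaches a value $a'\in[3a,3a+2L)$. All the values of $\xi$ involved lie in $[a,4a]$, so (\ref{adm}) holds and $\xi\ell/p\leq5\delta$. There are at most $2a/L$ steps, of total length at most $12/L$.

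Finally, we go from $(\pm a',p)$ to $(m^+,0)$ by Proposition~\ref{prop:turn}, where
\[
m^+:=\left\lfloor\sqrt{p^2+(a')^2-a^2}\right\rfloor.
\]

The total length is at most $12/L+8\ell/m\leq30/\ell$. By adding an interval where $u=0$, we make it equal to $T:=30/\ell$. Since $p^2\geq m^2-3a^2$, we have
\[
(m^+)^2\geq p^2+9a^2-2a^2\geq m^2+4a^2,
\]
and hence $m^+\geq m(1+\delta^2/\ell^2)$. It follows that
\[
(\log m^+)^2-(\log m)^2\geq\frac{\delta^2\log m}{\ell^2}\geq\frac{\delta^2}{2A\ell}=\frac{\delta^2T}{60A}.
\]
The remaining assertions are immediate for large $m$.
\end{proof}

\subsubsection*{Conclusion of the proof of Theorem~\ref{thm:main}}

\head{Finite regularity}
Let $\delta:=M/(5K_0)$ and $\Gamma_j:=K_j/K_0$. We start from an integer $m_0\geq m_*(k,\delta)$, we set $m_{i+1}:=m_i^+$, and we place the corresponding cycles on consecutive intervals $[t_i,t_{i+1}]$, with $t_0=0$. Since $m_i\leq2^im_0$, the lower bound for $T$ in (\ref{gain}) shows that $t_i\to+\infty$. We obtain a smooth field on $[0,+\infty)\times\T^2$ that satisfies (\ref{u-bounds}).

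The solution with datum $\cos(m_0x_1)$ is the real part of the solution with datum $e^{im_0x_1}$. Hence $N_\theta(t)\geq m_i/2$ in $[t_i,t_{i+1}]$. We sum (\ref{gain}), and use that $A\leq22k$ and $t_{i+1}-t_i\leq1$. This gives
\begin{equation}\label{N-growth}
\log N_\theta(t)\geq\delta\sqrt{\frac{t-1}{1320\,k}}-1\qquad\forall t\geq1.
\end{equation}
By (\ref{energy}),
\begin{equation}\label{D-N}
D_\theta(t)\geq\log\int_{t-1}^tN_\theta(t')^2\,dt'\geq\inf_{t'\in[t-1,t]}\log N_\theta(t').
\end{equation}
These two estimates prove statement (1).

\head{Infinite regularity}
We begin in the same way, but we let the regularity index increase from time to time. We pass from $k$ to $k+1$ at a later time $t_i\geq k$, chosen so large that $m_i\geq m_*(k+1,\delta)$ and
\[
\delta\sqrt{\frac{t-1}{1320(k+1)}}-1\geq g(t+1)\qquad\forall t\geq t_i.
\]
Such a time exists, because $g(t)=o(\sqrt t)$, and because $t_i$ and $m_i$ would tend to infinity if the index were kept constant.

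Since the index is nondecreasing, (\ref{N-growth}) holds at each time with the index in use at that time. Thus $\log N_\theta(t)\geq g(t+1)$ for large $t$, and (\ref{D-N}) gives $D_\theta(t)\geq g(t)$. For each $j$, we have $\|u(t)\|_{C^j}\leq\Gamma_jM$ as soon as the index has reached $j$. The previous times form a bounded interval, on whose closure $u$ is smooth. This proves statement (2).
\qed

\subsubsection*{Proof of Corollary~\ref{cor:batchelor}}

Consider the example in statement (2) of Theorem~\ref{thm:main}, with $\kappa=M=1$ and $g(t)=t^{1/3}$. We can take its initial frequency $m_0$ larger than $|n|$. Up to exchanging the coordinates, we can assume that $n$ is not parallel to $n':=(m_0,0)$. We claim that there exists a bridge from $n$ to $n'$.

As in Proposition~\ref{prop:turn}, we write $n=(\nu_1,p)$ and $n'=(\nu_2,p)$. Here $p\neq0$ and $\nu_2\neq0$. We choose a smooth real periodic function $S$ such that $e^{i\nu_1y+iS(y)}$ is close to $e^{i\nu_2y}$ in $L^2$ over a period.

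Let $\beta\geq0$ be smooth, with integral one and support in $(0,\ep)$, and let $W_0=-\beta(t)S(y)$. The function $\exp(i\nu_1y+iS\int_0^t\beta)$ solves (\ref{1D}) with this potential, up to an error that is bounded independently of $\ep$. Since (\ref{1D}) is contractive in $L^2$, the solution $f_0$ with datum $e^{i\nu_1y}$ is as close as we wish to $e^{i\nu_2y}$ at time $\ep$. By the smoothing effect of the heat equation, on $[1,4]$ it is as close as we wish to $F_2:=e^{i\nu_2y-\nu_2^2t}$, in $C^2$ with respect to $(t,y)$.

Let $F:=F_2+\chi(t)(f_0-F_2)$, where $\chi$ is smooth, $\chi=1$ for $t\leq2$, and $\chi=0$ for $t\geq3$. Lemma~\ref{lemma:correct}, with $\Omega=\{t>1\}$ and $r$ defined by (\ref{scalar}), gives the required bridge.

We place this bridge before the example. The resulting field $u$ is bounded in every $C^j$. For the solution with datum $\cos(n\cdot x)$ we have $N_\theta(t)\to+\infty$, which implies both limits in the statement. For diffusivity $\kappa$ we use the field $\kappa u(\kappa t,x)$, whose $C^k$ norm is at most one when $\kappa$ is small.
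\qed

\section{Proof of the lower bound}\label{sec:lower}

In this section $d\geq2$ is arbitrary, $\kappa=1$, and $\|\cdot\|$ is the norm of $L^2(\re\times\T^d)$.

\subsubsection*{A Carleman estimate}

\begin{prop}[Carleman estimate with weak convexity]\label{prop:carleman}
There exists an absolute constant $C_0$ with the following property. Let $M>0$ and $a>0$, let $N$ be large enough depending on $d$, $M$, $a$, and let $a/\log N\leq\ep\leq1$. Let $v(t,x)$ be a real measurable vector field with $|v|\leq M$, whose spatial Fourier modes have length at most $N^{1/8}$. Set
\[
\mathcal P:=\partial_t-\Delta+v\cdot\nabla-N^2-\ep N^2t.
\]
Then
\[
N\|w\|+\|\nabla w\|\leq C_d\,\ep^{-1/2}\exp(C_0M^2/\ep)\,\|\mathcal Pw\|
\]
for every $w\in H^1(\re;L^2)\cap L^2(\re;H^2)$ supported in $|t|\leq N^{-1/2}$.
\end{prop}

\begin{proof}
Constants in $O(\cdot)$ may depend on $d$, $M$, $a$. Bernstein's inequality gives $\nabla v=O(N^{1/8})$.

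\head{The exponential factors}
We fix a smooth nonincreasing function $\zeta$ on $[0,+\infty)$, equal to $1$ near $0$ and to $0$ on $[1,+\infty)$. For $r>0$ and $\sigma=(\sigma_1,\sigma_2)\in\re^2$ we set
\[
K(\sigma):=\frac{\zeta(|\sigma|/r)}{2\pi(\sigma_1-i\sigma_2)},
\qquad
J(\sigma):=-\frac{\zeta'(|\sigma|/r)}{2\pi r|\sigma|}.
\]
Then $J$ is real and smooth, and
\[
(\partial_{\sigma_1}-i\partial_{\sigma_2})K=\delta_0-J,\qquad
\|K\|_{L^1}\leq r,\qquad \|\nabla J\|_{L^1}\leq C_1/r,
\]
where $\delta_0$ is the Dirac mass and $C_1$ is absolute. We choose $r:=4C_1M/(\ep N)$.

Let $\chi$ be a smooth function with values in $[0,1]$, supported in $(1/2,2)$ and equal to $1$ on $[3/4,3/2]$. For $\xi\in\re^d$ we define
\begin{align*}
\Phi_\xi(t,x)&:=\chi(|\xi|/N)\int_{\re^2}K(\sigma)\,i\xi\cdot v(t-\sigma_1,x-2\sigma_2\xi)\,d\sigma,
\\
V_\xi(t,x)&:=\int_{\re^2}J(\sigma)\,\xi\cdot v(t-\sigma_1,x-2\sigma_2\xi)\,d\sigma.
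\end{align*}
Integration by parts in $\sigma$ gives
\begin{equation}\label{gauge}
(\partial_t-2i\xi\cdot\nabla)\Phi_\xi=i\chi(|\xi|/N)\,(\xi\cdot v-V_\xi)
\end{equation}
and, for $|\xi|\leq2N$,
\begin{equation}\label{V}
|2\xi\cdot\nabla V_\xi|\leq2NMC_1/r=\ep N^2/2.
\end{equation}
Moreover,
\begin{equation}\label{Phi}
|\Phi_\xi|\leq2NMr=8C_1M^2/\ep=O(\log N).
\end{equation}
Differentiating under the integral sign, and using (\ref{gauge}) for the time derivative, we find
\begin{equation}\label{DPhi}
\begin{gathered}
\nabla_x\Phi_\xi=O(N^{1/8}\log N),\qquad
\partial_t\Phi_\xi=O(N^{9/8}\log N),
\\
\nabla_\xi\Phi_\xi=O(N^{-7/8}\log^2N).
\end{gathered}
\end{equation}

\head{Localization in frequency}
Let $R:=\lfloor N^{1/4}\rfloor$. We take $\psi\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. For $\xi\in R\Z^d$, let $\Pi_\xi$ be the Fourier multiplier with symbol $\psi((n-\xi)/R)$, and let
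\[
w_\xi:=\Pi_\xi w,\qquad \|f\|_\xi:=\|e^{\Phi_\xi}f\|.
\]
We write $\xi'\sim\xi$ when all components of $\xi'-\xi$ have modulus at most $3R$. By (\ref{DPhi}), in this case the norms $\|\cdot\|_\xi$ and $\|\cdot\|_{\xi'}$ differ at most by a factor two.

Consider an integral operator in $x$ whose kernel on $\re^d$ is bounded by $R^dH(R(x-x'))$, with $H$ fixed and rapidly decreasing. Its norm with respect to $\|\cdot\|_\xi$ is $O(1)$. Indeed, for $|x-x'|\leq N^{-1/6}$ the ratio of the weights at $x$ and $x'$ is bounded, by (\ref{DPhi}). Elsewhere the ratio is at most a fixed power of $N$, by (\ref{Phi}), while that part of the kernel has mass smaller than every power of $N$.

This observation yields the weighted Bernstein inequalities
\begin{equation}\label{bern}
\|(\nabla-i\xi)^jw_\xi\|_\xi=O(R^j)\|w_\xi\|_\xi,\qquad j=1,2.
\end{equation}
It also shows that $[\Pi_\xi,v]$ has norm $O(N^{1/8}/R)$. Since
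\[
\Pi_\xi\mathcal Pw-\mathcal Pw_\xi=\sum_{\xi'\sim\xi}[\Pi_\xi,v]\cdot\nabla w_{\xi'},
\]
we obtain
\begin{equation}\label{comm}
\|\Pi_\xi\mathcal Pw-\mathcal Pw_\xi\|_\xi\leq O(N^{-1/8})\sum_{\xi'\sim\xi}(N+|\xi'|)\|w_{\xi'}\|_{\xi'}.
\end{equation}

\head{Estimate of a single piece}
We claim that
\begin{equation}\label{piece}
\|\mathcal Pw_\xi\|_\xi\geq c\sqrt\ep\,(N+|\xi|)\|w_\xi\|_\xi
\end{equation}
with an absolute constant $c>0$. Let $g:=e^{\Phi_\xi-i\xi\cdot x}w_\xi$, so that $\|g\|=\|w_\xi\|_\xi$.

Suppose first that $3N/4\leq|\xi|\leq3N/2$. By (\ref{gauge}) and (\ref{bern}), the function $e^{\Phi_\xi-i\xi\cdot x}\mathcal Pw_\xi$ differs from $(\mathcal S+\mathcal A)g$ by a term of norm $O(R^2)\|g\|$, where
\[
\mathcal S:=-2i\xi\cdot\nabla+|\xi|^2-N^2-\ep N^2t,
\qquad
\mathcal A:=\partial_t+iV_\xi.
\]
The operator $\mathcal S$ is symmetric and $\mathcal A$ is antisymmetric. By (\ref{V}),
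\[
\mathcal S\mathcal A-\mathcal A\mathcal S=\ep N^2+2\xi\cdot\nabla V_\xi\geq\ep N^2/2.
\]
Hence $\|(\mathcal S+\mathcal A)g\|^2\geq\ep N^2\|g\|^2/2$. Since $R^2=o(\sqrt\ep N)$, this gives (\ref{piece}).

For the other values of $\xi$ we have $\big||\xi|^2-N^2\big|\geq(N^2+|\xi|^2)/4$. We use (\ref{DPhi}), (\ref{bern}) and $|t|\leq N^{-1/2}$. They show that $e^{\Phi_\xi-i\xi\cdot x}\mathcal Pw_\xi$ differs from $g_t+(|\xi|^2-N^2)g$ by a term of norm $O(|\xi|R+N^{3/2})\|g\|$. The norm of $g_t+(|\xi|^2-N^2)g$ is at least $\big||\xi|^2-N^2\big|\,\|g\|$, and (\ref{piece}) follows again.

\head{Summation}
We square (\ref{piece}) and sum over $\xi$. The errors (\ref{comm}) are absorbed because $N^{-1/8}=o(\sqrt\ep)$. Thus
\[
\ep\sum_\xi(N+|\xi|)^2\|w_\xi\|_\xi^2\leq C\sum_\xi\|\Pi_\xi\mathcal Pw\|_\xi^2.
\]
We remove the weights by (\ref{Phi}) and apply Plancherel's theorem. This proves the result with $C_0=16C_1$.
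\end{proof}

\subsubsection*{Conclusion of the proof of Theorem~\ref{thm:lower}}

It is enough to consider the case $\sup|u|<M$. The norm $\|\theta(t)\|_{L^2}$ is continuous and nonincreasing. Since $u$ is bounded, $\theta$ belongs to $H^1_tL^2_x\cap L^2_tH^2_x$ on compact subintervals of $(0,+\infty)$.

\head{Comparison function}
We set
\[
b^2:=\frac{32C_0M^2}{\alpha},\qquad
\Psi(t):=\int_0^t\exp\left(2b\sqrt{t'+t_*}\right)dt',\qquad
H(t):=e^{\Psi(t)}\|\theta(t)\|_{L^2},
\]
where $t_*$ is a large parameter. We fix $t_1>0$ with $\theta(t_1)\neq0$. If $t_*$ is large, then $H<H(t_1)$ on $[0,t_1/2]$. We claim that, for $t_*$ large enough,
\begin{equation}\label{claim}
\|\theta(T)\|_{L^2}\geq H(t_1)\,e^{-\Psi(T+1)}\qquad\forall T\geq t_1.
\end{equation}
Since $\log\Psi(T+1)\sim2b\sqrt T$, this proves the theorem with $C_*=2\sqrt{32C_0}$.

Suppose that (\ref{claim}) fails for some $T$. Then $H<H(t_1)$ on $[T,T+1]$, and therefore the maximum of $H$ on $[0,T+1]$ is attained at some $t_0\in[t_1/2,T]$. Let
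\[
N:=\Psi'(t_0)^{1/2},\qquad \ep:=\frac{b^2}{2\log N},
\]
so that $\Psi''(t_0)=2\ep N^2$. By increasing $t_*$ we make $N$ as large as we wish, independently of $T$. For $|t|\leq N^{-1/2}$ we then have $t_0+t\in(0,T+1)$ and $\Psi''(t_0+t)\geq3\ep N^2/2$.

\head{A solution concentrated in time}
Let
\[
z(t):=\exp\left(N^2t+\frac{\ep N^2t^2}{2}\right)\frac{\theta(t_0+t)}{\|\theta(t_0)\|_{L^2}}.
\]
The maximality of $H(t_0)$ and Taylor's formula give
\[
\|z(t)\|_{L^2}\leq\exp(-\ep N^2t^2/4)\qquad\text{for }|t|\leq N^{-1/2}.
\]
The monotonicity of $\|\theta\|_{L^2}$ gives $\|z(t)\|_{L^2}\geq1/e$ for $-N^{-2}\leq t\leq0$.

We set $w(t):=\chi_0(N^{1/2}t)z(t)$, where $\chi_0\in C_c^\infty((-1,1))$ equals $1$ on $[-1/2,1/2]$. Then $N\|w\|\geq1/e$.

Let $v$ be obtained from $u(t_0+\cdot)$ by a smooth Fourier cutoff at scale $N^{1/8}$, with symbol equal to one near the origin, and extended by zero for $|t|>N^{-1/2}$. The bound in $C^\alpha$ implies $|u(t_0+t)-v(t)|\leq CN^{-\alpha/8}$ for $|t|\leq N^{-1/2}$. In particular $|v|\leq M$ for large $N$. The equation for $\theta$ gives
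\[
\mathcal Pw=(v-u(t_0+\cdot))\cdot\nabla w+N^{1/2}\chi_0'(N^{1/2}t)z.
\]
By the choice of $b$ we have $\exp(C_0M^2/\ep)=N^{\alpha/16}$. Proposition~\ref{prop:carleman} therefore yields
\[
N\|w\|+\|\nabla w\|\leq C\sqrt{\log N}\,N^{\alpha/16}\left(N^{-\alpha/8}\|\nabla w\|+N^{1/2}e^{-\ep N/16}\right).
\]
For large $N$ the first term on the right is absorbed, and the second one tends to zero. This contradicts $N\|w\|\geq1/e$, and proves (\ref{claim}). The last assertion of the theorem follows by letting $\alpha\to+\infty$.
\qed

\head{Proof of Remark~\ref{rmk:cont}}
We fix $\ep\in(0,1]$ and repeat the argument with $\Psi'(t)=\exp(2\ep(t+t_*))$. Now the constant in Proposition~\ref{prop:carleman} does not depend on $N$, while $u-v$ tends to zero uniformly as $N\to+\infty$. We obtain (\ref{claim}) again, and hence $\limsup D_\theta(t)/t\leq2\ep$. Since $\ep$ is arbitrary, the conclusion follows.
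\qed

\end{document}
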